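# Fisher–Hartwig asymptotics for trapped free fermions and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be the restriction to a Lipschitz domain of a spectral projection of $-h^2\Delta+V$ on $\mathbb R^d$. We obtain the asymptotics of $\ln\det(I+(e^\lambda-1)T)$ and $\operatorname{Tr}f(T)$ as $h\to0$, including the term of order $h^{1-d}$. This term consists of an integral over the classical flow and a universal constant given by the Barnes $G$-function. As an application, we prove the conjecture of Smith, Le Doussal, Majumdar and Schehr on the cumulants and the entanglement entropy of trapped fermions, and extend it to potentials and domains without symmetry. The formulas hold at every Fermi level for single wells on the line and their radial analogues, and at most Fermi levels for arbitrary potentials. A double well shows that exceptional levels occur.

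## 1 Introduction

This paper deals with the spectral projections
$$Q=1_{(-\infty,\mu_h]}(H),\qquad H=-h^2\Delta+V\ \text{ on }L^2(\mathbb R^d),\qquad \mu_h=\mu+O(h),\tag{1.1}$$
where $d\ge1$ and $h\to0$, possibly along a sequence. The potential is real and smooth, with $\nabla V\neq0$ on $\{V=\mu\}$. For some $m>0$, all its derivatives are $O(\langle x\rangle^m)$, and $V\ge c\langle x\rangle^m$ for large $|x|$.

The kernel of $Q$ defines a determinantal point process, which describes free fermions in the trap $V$ at zero temperature. Let $\Lambda$ be a bounded open set with Lipschitz boundary such that $V\ne\mu$ on $\partial\Lambda$. Put $P=1_\Lambda$ and $T=PQP$. The number $\mathcal N$ of particles in $\Lambda$ has the generating function
$$F_h(\lambda)=\mathbb E\,e^{\lambda\mathcal N}=\det\big(I+(e^\lambda-1)T\big),\qquad\lambda\in\mathbb R.\tag{1.2}$$
For $\lambda<0$ this is a gap probability of the thinned process. The Rényi entanglement entropies of $\Lambda$ are $\mathcal S_q=\operatorname{Tr}s_q(T)$, where $s_q(t)=\frac1{1-q}\ln(t^q+(1-t)^q)$, $q>0$, and $s_1$ is defined as a limit.

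Precise asymptotics of (1.2) are known when the process comes from random matrix theory. For $d=1$, $V=x^2$, $\mu_h=1$ and $h=1/(2n)$ it is the $n\times n$ GUE, and Its and Krasovsky [IK] proved for the half-line $(0,\infty)$ that
$$\ln F_h(\lambda)=\frac{\lambda n}2+\frac{\lambda^2}{4\pi^2}\ln(8n)+\mathcal G(\lambda)+o(1),\qquad \mathcal G(\lambda)=\ln\Big[G\Big(1+\frac{i\lambda}{2\pi}\Big)G\Big(1-\frac{i\lambda}{2\pi}\Big)\Big],\tag{1.3}$$
where $G$ is the Barnes function. The same constant appears for the sine kernel [BW], the Airy kernel [BB] and the higher order Airy kernels [XHXZZ].

Much less is known for a general trap. Without a potential, $\operatorname{Tr}f(T)$ has a term of order $h^{1-d}\ln(1/h)$, conjectured by Widom and established by Sobolev [S]; see [LSS] for the entropy. For the operators (1.1), Deleporte and Lambert [DL] found this term for the variance, with remainder $O(h^{1-d})$, and conjectured it for general $f$. Such Widom asymptotics are the subject of a recent preprint of Ma and Zheng [MZ], and no novelty is claimed here for the logarithmic term.

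The next term was predicted by Smith, Le Doussal, Majumdar and Schehr [SLMS], for intervals when $d=1$ and for balls in a central potential when $d\geq2$; see also [DSVC]. They computed the variance by a formal WKB argument. They conjectured that all higher cumulants, and the differences $\mathcal S_q-\frac{\pi^2}6(1+\frac1q)\operatorname{Var}\mathcal N$, are asymptotic to universal multiples of one boundary quantity. To our knowledge, this has been proved only for traps that reduce to random matrix ensembles.

We prove these predictions by adapting the evaluation of the constant in Xia, Hao, Xu, Zhang and Zhao [XHXZZ]. There, the derivative of the determinant in the thinning parameter is split into two parts. One is computed from a scalar global parametrix. The other is local and independent of the model, so it can be read off from a known case. Our kernels have no matrix Riemann–Hilbert (RH) problem, and we instead solve a scalar RH problem in the time variable along each classical trajectory.

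## 2 Main results

Let $\Sigma=\{|\xi|^2+V(x)=\mu\}$, with Liouville measure $d\sigma=\delta_0(|\xi|^2+V-\mu)\,dx\,d\xi$. Let $x(t)$ denote the position along the Hamiltonian flow $\Phi_t$ of $|\xi|^2+V$.

Let $\mathcal B$ be the set of pairs $(x,\xi')$ with $x\in\partial\Lambda$, $\xi'$ tangent to $\partial\Lambda$ at $x$, and $|\xi'|^2<\mu-V(x)$. It carries the measure $d\xi'\,dS(x)$. If $d=1$, it is the set of endpoints of $\Lambda$ in $\{V<\mu\}$, with counting measure. On $\mathcal B$ put $k=(\mu-V(x)-|\xi'|^2)^{1/2}$, and define
$$A=|\mathcal B|,\qquad \mathsf m(t)=\sigma\{x(0)\in\Lambda,\ x(t)\notin\Lambda\},$$
$$L(h)=\int_h^\infty\frac{\mathsf m(t)}{t^2}\,dt+\int_{\mathcal B}\big(\ln(4k^2)-1\big).\tag{2.1}$$
We show in Section 5.2 that $L(h)=(A+o(1))\ln(1/h)$, and that $L(h)-A\ln(1/h)$ converges if $\partial\Lambda$ is $C^2$.

If $d\ge2$ and both $V$ and $\Lambda$ are radial, we call the eigenspaces of the spherical Laplacian *sectors*. Otherwise the only sector is $L^2(\mathbb R^d)$. Let $n_l^-(\kappa)$ and $n_l^+(\kappa)$ count, with multiplicity, the eigenvalues of $H$ in the $l$-th sector that lie in $(\mu_h-\kappa h,\mu_h]$ and $(\mu_h,\mu_h+\kappa h]$. The Fermi level is *non-resonant* if
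$$\lim_{\kappa\to0}\limsup_{h\to0}\ h^{d-1}\sum_l\min\big(n_l^-(\kappa),n_l^+(\kappa)\big)=0.\tag{2.2}$$

### 2.1 Asymptotics of $F_h(\lambda)$ and $\operatorname{Tr}f(T)$

**Theorem 2.1.** *If (2.2) holds, then for every real $\lambda$,*
$$\ln F_h(\lambda)=\lambda\,\mathbb E\mathcal N+(2\pi h)^{1-d}\Big[\frac{\lambda^2}{4\pi^2}L(h)+A\,\mathcal G(\lambda)+o(1)\Big].\tag{2.3}$$

Let $\mathsf t(u)=1/(1+e^{-u})$. For $f\in C^2(0,1)$ with $f(0)=f(1)=0$, write $\varphi=f\circ\mathsf t$ and set
$$\|f\|_\alpha=\max_{j\le2}\sup_ue^{\alpha|u|}|\varphi^{(j)}(u)|,\quad I_0(f)=\int_{\mathbb R}\varphi\,du,\quad I_1(f)=-\int_{\mathbb R}\varphi(u)\operatorname{Re}\Psi\Big(\frac12+\frac{iu}{2\pi}\Big)du,$$
where $\Psi=\Gamma'/\Gamma$.

**Theorem 2.2.** *Suppose that $\|f\|_\alpha<\infty$ for some $\alpha\in(0,\frac12]$, and define $\Delta_h(f)$ by*
$$\operatorname{Tr}f(T)=\frac{(2\pi h)^{1-d}}{2\pi^2}\big[I_0(f)L(h)+\Delta_h(f)\big].$$
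*Then $|\Delta_h(f)|\le C_\alpha\|f\|_\alpha$. If (2.2) holds, then $\Delta_h(f)=A\,I_1(f)+o(1)$.*

**Corollary 2.3.** *If (2.2) holds, the cumulants $\mathsf C_j$ of $\mathcal N$ satisfy, for $n\ge2$,*
$$\mathsf C_2=\frac{(2\pi h)^{1-d}}{2\pi^2}\big[L(h)+(1+\gamma_E)A+o(1)\big],\qquad \mathsf C_{2n-1}=o(h^{1-d}),$$
$$\mathsf C_{2n}=(2\pi h)^{1-d}\Big[(-1)^{n+1}\frac{(2n)!\,\zeta(2n-1)}{n(2\pi)^{2n}}A+o(1)\Big],$$
*where $\gamma_E$ is Euler's constant. For every $q>0$,*
$$\mathcal S_q=\frac{\pi^2(q+1)}{6q}\,\mathsf C_2+(2\pi h)^{1-d}\,\frac A2\Big[\frac{I_1(s_q)}{\pi^2}-\frac{q+1}{6q}(1+\gamma_E)\Big]+o(h^{1-d}).$$

*Proof.* By (3.1) below, $\mathsf C_j=\operatorname{Tr}f(T)$ for $j\geq2$, with the polynomial $f=\partial_\lambda^{j-1}f_\lambda|_{\lambda=0}$. Apply Theorem 2.2, using $I_0(f_\lambda)=\lambda$, formula (6.5), and the Taylor series of $\mathcal G$. For the entropy, $\|s_q\|_\alpha<\infty$ when $\alpha<q$, and $I_0(s_q)=\pi^2(q+1)/(6q)$. ∎

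**Remark 2.4.** For a centered ball of radius $R$ in a central potential, $(2\pi h)^{1-d}A=2(k_FR)^{d-1}/\Gamma(d)$ with $k_F=\sqrt{\mu-V(R)}/h$. The corollary is then the conjecture of [SLMS], in semiclassical scaling.

For an interval $(a,b)$ inside a single well, let $\tau$ be the period, and let $\tau\theta_x/(2\pi)$ be the travel time from the left turning point to $x$. Summing $t^{-2}$ over periods in (2.1) gives
$$L(h)=2\ln\frac{4\tau k(a)k(b)}{\pi h}+\ln\Big(\sin\theta_a\sin\theta_b\,\frac{\sin^2\frac{\theta_a-\theta_b}2}{\sin^2\frac{\theta_a+\theta_b}2}\Big)+o(1),$$
which yields the variance formula of [SLMS].

### 2.2 Non-resonant and resonant Fermi levels

**Theorem 2.5.** *Condition (2.2) holds for every $\mu_h=\mu+O(h)$ in each of the following cases:*

1. *the periodic points of the flow on $\Sigma$ have measure zero;*
2. *$d=1$ and $\{V<\mu\}$ is an interval;*
3. *$d\ge2$, $V$ and $\Lambda$ are radial, and $\{r>0:r^2(\mu-V(r))>M\}$ is connected for each $M>0$.*

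*For arbitrary $V$ and $\Lambda$ as in Section 1, and $\mu_h=\mu+h\theta$, the terms $o(1)$ in Theorems 2.1 and 2.2 tend to zero in $L^1([-1,1],d\theta)$.*

Exceptional Fermi levels cannot be excluded in general.

**Proposition 2.6.** *Let $d=1$, let $V$ be even, and let $\{V<\mu\}$ consist of two intervals. Let $\Lambda$ be an interval compactly contained in one of them, and let $\varrho>0$ be the fraction of a period that the orbit spends in $\Lambda$. For a suitable $\mu_h=\mu+O(h)$, the right side of (2.3) must be corrected by $\ln\cosh(\lambda\varrho/2)$, and the limit of $\mathsf C_4$ by $-\varrho^4/8$.*

The proofs are arranged as follows. Section 3 contains the differential identity and a priori estimates. Sections 4 and 5 treat the regions away from and near $\partial\Lambda$. Section 6 combines them and identifies the constant.

## 3 Differential identity and wave packets

Differentiating (1.2) gives
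$$\partial_\lambda\ln F_h=\operatorname{Tr}T+\operatorname{Tr}f_\lambda(T),\qquad f_\lambda(t)=\frac{e^\lambda t}{1+(e^\lambda-1)t}-t.\tag{3.1}$$
We have $f_\lambda(\mathsf t(u))=\mathsf t(u+\lambda)-\mathsf t(u)$. Hence $I_0(f_\lambda)=\lambda$ and $\|f_\lambda\|_\alpha\le Ce^{\alpha|\lambda|}$. Also $|f_\lambda(t)|\le e^{|\lambda|}t(1-t)$, so with $P^\perp=I-P$,
$$|\langle\psi,f_\lambda(T)\psi\rangle|\le e^{|\lambda|}\|P^\perp Q\psi\|^2\qquad\text{if }P\psi=\psi.\tag{3.2}$$

All estimates below are uniform for $(\mu_h-\mu)/h$ in a bounded set. Fix an even $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Put
$$\delta(x)=\min(1,\operatorname{dist}(x,\partial\Lambda)),\qquad X_r=\{x\in\Lambda:r\le\delta(x)\le4r\}.$$
The assumptions on $\partial\Lambda$ give $|\{\delta\le r\}|+\sigma\{\delta\le r\}\le Cr$ for $r<1$.

### 3.1 Propagation of wave packets

Choose a smooth nondecreasing function $\mathsf g$ with $\mathsf g(E)=E$ for $E\le\mu+1$ and $\mathsf g(E)=\mu+2$ for large $E$. Set
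$$K=\frac{\mathsf g(H)-\mu_h}h,\qquad p=\mathsf g(|\xi|^2+V)-\mu,\qquad e_h=\mu+2-\mu_h.$$
Then $Q=1(K\le0)$ and $\|K\|\le C/h$. By the semiclassical functional calculus [DS, Theorem 8.7], $hK-e_h$ is the Weyl quantization of a symbol equal to $p-2+O(h)$ in the Schwartz class. From now on $\Phi_t$ is the flow of $p$, which is unchanged near $\Sigma$. Fix $c_0>0$ with $4c_0|\nabla_\xi p|\le1$.

For a scale $R\in[h,1]$ and $\rho=(x,\xi)$, define
$$w=\sqrt{hR},\qquad\varepsilon=\frac hw=\frac wR,\qquad\psi_\rho[g](y)=w^{-d/2}g\Big(\frac{y-x}w\Big)e^{i\xi\cdot(y-x)/h}.$$
We write $\psi_\rho$ when $g$ is a fixed smooth function of norm one supported in the unit ball. By Plancherel's theorem,
$$(2\pi h)^{-d}\int\vartheta(x)\,|\psi_\rho\rangle\langle\psi_\rho|\,d\rho=\vartheta*|\psi_0|^2.\tag{3.3}$$
Put $|\rho|_R=|x|/R+|\xi|$. For profiles in a bounded set of Schwartz functions, integration by parts gives
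$$|\langle\psi_\rho[g_1],\psi_{\rho'}[g_2]\rangle|\le C_N\langle|\rho-\rho'|_R/\varepsilon\rangle^{-N}.\tag{3.4}$$

**Lemma 3.1.** *The following hold uniformly in $h,R,\rho$, and for $g_0$ in a bounded set of Schwartz functions.*

*(a) $hK\psi_\rho[g_0]=\psi_\rho[(p(\rho)+\varepsilon D_\rho+\varepsilon^2B_\rho)g_0]$, where $D_\rho=R\nabla_xp(\rho)\cdot y-i\nabla_\xi p(\rho)\cdot\nabla_y$ and $B_\rho$ is bounded on the Schwartz class. Moreover $\|1(hK\le1)\psi_\rho[g_0]\|\le C_N\langle\rho\rangle^{-N}$.*

*(b) For bounded $t/R$, we have $e^{-itK}\psi_\rho[g_0]=\psi_{\Phi_t\rho}[g_t]$ with $g_t$ bounded in the Schwartz class.*

*(c) If $\operatorname{dist}(X,X')\ge r$, $r\le1$ and $|t|\le c_0r$, then $\|1_{X'}e^{-itK}1_X\|\le C_N(h/r)^N$.*

*Proof.* On profiles, $hK$ acts as the Weyl operator, with Planck constant one, whose symbol is that of $hK$ evaluated at $(x+R\varepsilon y,\xi+\varepsilon\eta)$. Taylor's formula gives the identity in (a). The symbol of $B_\rho$ is real, and its derivatives of order $j$ are $O(\langle(y,\eta)\rangle^{(2-j)_+})$. The last norm in (a) is at most $C\|(hK-e_h)\psi_\rho[g_0]\|$, and $hK-e_h$ has a Schwartz symbol.

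Part (b) is the classical propagation of coherent states [CR]. Up to a phase, $iR\,\partial_tg_t=B_{\Phi_t\rho}g_t$. Commuting this equation with monomials in $y,\nabla_y$ and using Gronwall's inequality bounds all seminorms.

In (c) we may assume that $h/r$ is small. Take $R=r$ and insert (3.3), with $\vartheta=1$, on both sides of $e^{-itK}$. Only pairs with $|\rho'-\Phi_t\rho|_R\ge\frac12$ contribute. Since $\Phi_t$ preserves volume, (b), (3.4) and Schur's test give $O(\varepsilon^\infty)$. ∎

### 3.2 A priori bounds

Let $\nu_\rho$ be the spectral measure of $K$ in the state $\psi_\rho$, and let $\mathsf c_\rho(t)=\langle\psi_\rho,e^{-itK}\psi_\rho\rangle$.

Suppose that $\delta(x)\le10R$ and $|p(\rho)|\le c_1$, with $c_1$ small and fixed. Then $|\nabla_\xi p|+R|\nabla_xp|\ge c$ at $\rho$. For small $R$ this holds because $V\ne\mu$ on $\partial\Lambda$, and otherwise because $\nabla p\neq0$ on $\Sigma$. Hence $|\Phi_t\rho-\rho|_R\ge c|t|/R$ for $|t|\le t_0$, with a fixed $t_0\in(0,1)$. Lemma 3.1 and (3.4) now give
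$$\big|\partial_t^j\big(e^{itp(\rho)/h}\mathsf c_\rho(t)\big)\big|\le C_{j,N}\,w^{-j}\langle t/w\rangle^{-N},\qquad|t|\le\min(t_0,4R).\tag{3.5}$$
Integrate $e^{it\omega}\mathsf c_\rho(t)$ against a smooth function of $t/R$, supported in $(-t_0,t_0)$, whose Fourier transform majorizes $1_{[0,1]}$. This yields
$$\nu_\rho([\omega,\omega+1/R])\le C\varepsilon\,\langle(p(\rho)-h\omega)/\varepsilon\rangle^{-4},\qquad\omega\in\mathbb R.\tag{3.6}$$
The same nondegeneracy shows that $W(\rho)=\langle p(\rho)/\varepsilon\rangle^{-4}\langle\rho\rangle^{-4d-2}$ satisfies
$$\int_{\delta(x)\le10r}W^{1/2}\,d\rho\le Cr\varepsilon,\qquad r\le1.\tag{3.7}$$

**Lemma 3.2.** *If $\delta(x)\le10R$ and $w\le r\le R$, then*
$$\|\langle rK\rangle^{-5}1(hK\le1)\psi_\rho\|^2\le C\frac wr\,W(\rho).$$

*Proof.* If $|p(\rho)|\le c_1$, then (3.6) bounds the left side by
$$C\varepsilon\langle p/\varepsilon\rangle^{-4}\sum_{j\in\mathbb Z}\langle jr/R\rangle^{-10}\langle j\varepsilon\rangle^4.$$
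The sum is $O(R/r)$, since $\varepsilon\le r/R$.

If $|p(\rho)|>c_1$, then Lemma 3.1(a) and Chebyshev's inequality give $\nu_\rho\{|h\omega|\le c_1/2\}=O(\varepsilon^\infty)$. As $h/r\le\varepsilon$, the left side is $O(\varepsilon^{10})$. It is also $O(\langle\rho\rangle^{-\infty})$. The geometric mean of these bounds suffices, because $\varepsilon\le w/r$ and $p$ is bounded. ∎

Schatten bounds on pieces separated from the boundary are used in [KL] for translation invariant kernels. We need an analogue for $Q$.

**Lemma 3.3.** *If $x\in X_r$ and $2w\le r\le R$, then*
$$\|P^\perp Q\psi_\rho\|^2\le C\frac wr\,W(\rho).\tag{3.8}$$
*If $X=X_r$ with $h\le r\le1$, or $X=\Lambda\cap\{\delta\le h\}$, then for $0<\alpha\le1$,*
$$\operatorname{Tr}1_X(T-T^2)^\alpha\le C_\alpha h^{1-d}.\tag{3.9}$$

*Proof.* Write $1_{(-\infty,0]}=\phi_0+\phi_1$, where
$$\phi_0(\omega)=\int\frac{\chi(2t/c_0)\,e^{-it\omega}}{2\pi i(t-i0)}\,dt.$$
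Then $\phi_1$ is bounded and rapidly decreasing. For $X'=\Lambda\cap\{\delta\ge r/2\}$ and $|t|\le c_0r/2$, Lemma 3.1(c) gives $\|P^\perp e^{-itK}1_{X'}\|\le C_N\min((h/r)^N,|t|/h)$. Consequently
$$P^\perp Q1_{X'}=P^\perp\phi_1(rK)1_{X'}+O((h/r)^\infty)\tag{3.10}$$
in norm. A factor $1(hK\le1)$ may be inserted at the same cost. Now (3.8) follows from Lemma 3.2, the error being absorbed by a geometric mean as in its proof.

By Jensen's inequality, the trace in (3.9) is at most $\sum_n\mathsf s_n^{2\alpha}$, where $\mathsf s_n$ are the singular values of $P^\perp Q1_X$. Fix a large integer $N$. We give two bounds on $\mathsf s_n$.

First take $R=h$. Choose $\vartheta$ equal to $1$ on $X$, supported within distance $h$ of $X$, and smooth on the scale $h$. Then $\vartheta\psi_\rho$ is a packet with bounded profile. By (3.3), Jensen's inequality and Lemma 3.1(a),
$$\operatorname{Tr}(\vartheta Q\vartheta)^{1/N}\le(2\pi h)^{-d}\int\|Q\vartheta\psi_\rho\|^{2/N}d\rho\le Crh^{-d}.$$
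Thus $\mathsf s_n\le C(rh^{-d}/n)^{N/2}$. With $r=h$, this settles the case $X=\Lambda\cap\{\delta\le h\}$.

Next, choose a positive function $\phi_2\asymp\langle\omega\rangle^{-N}$ whose Fourier transform is supported in $[-c_0/N,c_0/N]$. Then $\phi_1/\phi_2^N$ is bounded. Let $X^j$ be the $jr/N$-neighborhood of $X$. Lemma 3.1(c) gives
$$\phi_2(rK)1_{X^j}=1_{X^{j+1}}\phi_2(rK)1(hK\le1)1_{X^j}+O((h/r)^N),\qquad 0\le j<N.$$
The main term has squared Hilbert–Schmidt norm $O(h^{1-d})$, by (3.3), (3.7) and Lemma 3.2 with $R=r$. Multiplying these $N$ identities and using (3.10), we get $\mathsf s_n\le C(h^{1-d}/n)^{N/2}+C(h/r)^N$.

The two bounds imply $\mathsf s_n\le C(h^{1-d}/n)^{N/4}$ for $n\ge h^{1-d}$. Taking $N>2/\alpha$ proves (3.9). ∎

### 3.3 Coordinates near the energy surface

Choose a smooth vector field $\mathcal Y$ near $\Sigma$ with $\mathcal Yp=1$ and with no $x$-component over a neighborhood of $\partial\Lambda$. For $\rho_*=(x_*,\xi_*)\in\Sigma$ and $|\varepsilon s|\le c_1$, write
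$$\rho=\exp(\varepsilon s\mathcal Y)\rho_*,\qquad p(\rho)=\varepsilon s,\qquad d\rho=\varepsilon(1+O(\varepsilon s))\,ds\,d\sigma(\rho_*).\tag{3.11}$$
We use these coordinates when $R=1$, or when $R$ is small and $\delta(x_*)\le10R$. In both cases $|\rho-\rho_*|_R\le C\varepsilon|s|$.

**Lemma 3.4.** *Let $\gamma(\rho)=\int\chi\big(\frac t{t_0R}\big)\mathsf c_\rho(t)\,dt$. There is a function $\gamma_*(\rho_*,s)$, independent of $h$ when $R=1$, such that*
$$\frac\gamma w=\gamma_*+O(\varepsilon^{1/4}\langle s\rangle^{-2}),\qquad\frac{|\gamma|}w+|\gamma_*|\le C_N\langle s\rangle^{-N},\qquad\int\gamma_*\,ds=2\pi.$$

*Proof.* The function $\mathsf c_*(u)=\langle g,e^{-iuD_{\rho_*}}g\rangle$ is Schwartz, uniformly, because the coefficient vector of $D_{\rho_*}$ has length comparable to one. Let $\gamma_*=\int e^{-ius}\mathsf c_*(u)\,du$. The last two assertions follow from (3.5) and Fourier inversion.

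Lemma 3.1(a) and Duhamel's formula give $|\mathsf c_\rho(wu)-e^{-ius}\mathsf c_*(u)|\le C\varepsilon\langle s\rangle\langle u\rangle^3$. A geometric mean with the rapid decay in $u$ gives $|\gamma/w-\gamma_*|\le C(\varepsilon\langle s\rangle)^{1/2}$. A second one, with the rapid decay in $s$, gives the first assertion. ∎

## 4 Asymptotic analysis away from the boundary

For points of $\Sigma$ over $\Lambda$, put
$$\mathcal J=\int_{\{t\in\mathbb R:\,x(t)\notin\Lambda\}}\frac{dt}{t^2}\le\frac C{\delta(x)}.$$
For a function $\vartheta$ on $\Lambda$, we shall estimate
$$\mathcal E(\vartheta,f)=(2\pi h)^{d-1}\operatorname{Tr}\vartheta f(T)-\frac{I_0(f)}{4\pi^2}\int_{x\in\Lambda}\vartheta\,\mathcal J\,d\sigma.$$
A *cutoff at scale* $r\in[h,\frac12]$ is a Lipschitz function supported in $X_r$ with $|\vartheta|+r|\nabla\vartheta|\le1$. For such a function, (3.9) gives
$$|\mathcal E(\vartheta,f)|\le C_\alpha\sup_ue^{\alpha|u|}|\varphi(u)|.\tag{4.1}$$

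### 4.1 Global parametrix

Let $0<2a\le\tau$. Let $E_{\rm in}\supset[-a,a]$ and $E_{\rm out}$ be disjoint measurable subsets of $[-\tau,\tau]$. They will be the times a packet spends inside and outside $\Lambda$. The remaining times are measured by
$$b=a\int_{\mathbb R\setminus(E_{\rm in}\cup E_{\rm out})}\frac{dt}{t^2}\in\Big[\frac{2a}\tau,2\Big].$$

**RH problem for $Y$**

1. $Y$ is analytic and bounded in $\mathbb C\setminus\overline{E_{\rm out}}$.
2. $Y_+=e^{-\lambda1_{E_{\rm out}}}Y_-$ almost everywhere on $\mathbb R$.
3. $Y(0)=1$.

A solution, bounded by $e^{|\lambda|/2}$, is
$$Y(z)=\exp\Big(\frac\lambda{2\pi i}\int_{E_{\rm out}}\Big(\frac1t-\frac1{t-z}\Big)dt\Big).\tag{4.2}$$
Put $\mathsf y(t)=(Y_-(t)-1)/(2\pi it)$. By (4.2) and Cauchy's estimate,
$$\mathsf y(0)=\frac\lambda{4\pi^2}\int_{E_{\rm out}}\frac{dt}{t^2},\qquad|\mathsf y(t)-\mathsf y(0)|\le Ce^{|\lambda|}\frac{|t|}{a^2}.\tag{4.3}$$

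In the next lemma, $K$ is any bounded self-adjoint operator, $P$ is any orthogonal projection, $Q=1(K\le0)$ and $T=PQP$.

**Lemma 4.1.** *Let $\psi=P\psi$ be a unit vector and $\psi_t=e^{-itK}\psi$. Assume that:*

- *$\|P^\perp\psi_t\|\le\eta$ on $E_{\rm in}$ and $\|P\psi_t\|\le\eta$ on $E_{\rm out}$, where $\eta':=\sqrt\eta\,(\tau/a+a\|K\|)\le1$;*
- *the spectral measure $\nu$ of $K$ at $\psi$ gives mass at most $M/\tau$ to each interval of length $1/\tau$, where $M\le a$.*

*Then, with an absolute constant $C$,*
$$\Big|\langle\psi,f_\lambda(T)\psi\rangle-\int\chi\Big(\frac t{4\tau}\Big)\mathsf y(t)\langle\psi,\psi_t\rangle\,dt\Big|\le Ce^{C|\lambda|}\Big(\frac Ma\sqrt b+\eta'\Big).$$

*Proof.* By scaling we take $a=1$. Implied constants in this proof have the form $Ce^{C|\lambda|}$. Write $\chi_1=\chi(\cdot/4\tau)$, $\hat n(\omega)=\int n(t)e^{-it\omega}dt$, and
$$Jn=\int n(t)\psi_t\,dt=\hat n(K)\psi.$$
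On an interval of length $1/\tau$ we have $\sup|\hat n|^2\le2\int(\tau|\hat n|^2+\tau^{-1}|\hat n'|^2)$. Summing over such intervals gives
$$\|Jn\|^2\le CM\|n\|_2^2\qquad\text{if }\operatorname{supp}n\subset[-4\tau,4\tau].\tag{4.4}$$

Now set
$$\varsigma=1-e^{-\lambda},\qquad n=\frac{1_{E_{\rm out}}Y_-}{2\pi it},\qquad v=Q(\psi+\varsigma Jn).$$
The function $(Y-1)/(2\pi iz)$ belongs to the Hardy space of each half-plane, and its lower boundary value minus its upper one is $\varsigma n$. Therefore $\hat{\mathsf y}=\varsigma1_{\omega\le0}\,\hat n$. It follows that $v=\hat U(K)\psi$, where
$$U=\frac{Y_-}{2\pi i(t-i0)},\qquad \hat U=1_{\omega\le0}(1+\varsigma\hat n).$$
Since $Y$ is bounded and analytic in $|z|>\tau$, both $U$ and $\mathsf y$ equal $\mathrm{const}/t+O(\tau/t^2)$ for $|t|\ge2\tau$, with corresponding bounds on derivatives. Hence
$$|\hat U-\widehat{\chi_1U}|+|\hat{\mathsf y}-\widehat{\chi_1\mathsf y}|=O(\langle\tau\omega\rangle^{-2}),\tag{4.5}$$
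also at $\omega=0$ by left continuity.

As $P^\perp\psi_t$ vanishes at $t=0$, we obtain
$$P^\perp v=\int\frac{\chi_1Y_-}{2\pi it}\,P^\perp\psi_t\,dt+O(\sqrt{M/\tau}).$$
The integral over $E_{\rm in}$ is $O(\eta')$, because $\|P^\perp\psi_t\|\le\min(\eta,|t|\|K\|)$ there. The integral over $E_{\rm out}$ is $Jn+O(\eta')$. The rest is $O(\sqrt{Mb})$ by (4.4). Thus
$$\|P^\perp v-Jn\|=O(\sqrt{Mb}+\eta').\tag{4.6}$$
For $\lambda=0$, this and (4.4) give $\|P^\perp Q\psi\|\le C(\sqrt M+\eta')$.

The operator $\mathcal A=I-\varsigma QP^\perp Q$ has an inverse of norm at most $e^{|\lambda|}$. It satisfies
$$\mathcal Av-Q\psi=\varsigma Q(Jn-P^\perp v),\qquad f_\lambda(T)=PQ(\mathcal A^{-1}-I)QP=\varsigma PQP^\perp\mathcal A^{-1}QP.$$
By (4.6), it follows that $P^\perp\mathcal A^{-1}Q\psi=Jn+O(\sqrt{Mb}+\eta')$, and so
$$\langle\psi,f_\lambda(T)\psi\rangle=\varsigma\langle P^\perp Q\psi,Jn\rangle+O(M\sqrt b+\eta').$$
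Since $\|PJn\|=O(\eta')$, we may drop $P^\perp$. Finally $\varsigma\langle\psi,QJn\rangle=\int\hat{\mathsf y}\,d\nu$. By (4.5), this differs from the stated integral by $O(M/\tau)$. ∎

### 4.2 Intermediate distances

**Proposition 4.2.** *Let $\vartheta$ be a cutoff at scale $r$, and let $\Theta=\min(1/r,r/h)^{1/9}$. Then*
$$|\mathcal E(\vartheta,f_\lambda)|\le Ce^{C|\lambda|}\Theta^{-1/4}.$$

*Proof.* By (4.1) we may assume that $\Theta$ is large. We again suppress factors $e^{C|\lambda|}$. Take $R=\Theta r$ and $\zeta=\sqrt{w/r}$. Then
$$R\le\Theta^{-8},\qquad\zeta\le\Theta^{-2},\qquad\varepsilon\le\zeta^2,\qquad r/h\le\zeta^{-5}.$$
The difference $\vartheta*|\psi_0|^2-\vartheta$ is $O(\zeta^2)$ and is supported in $X_{r/2}\cup X_{2r}$. Hence (3.2), (3.3) and (3.7)–(3.9) give
$$(2\pi h)^{d-1}\operatorname{Tr}\vartheta f_\lambda(T)=\frac1{2\pi h}\int_{|p|\le\varepsilon\zeta^{-1/2}}\vartheta(x)\langle\psi_\rho,f_\lambda(T)\psi_\rho\rangle\,d\rho+O(\zeta).\tag{4.7}$$

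Use the coordinates (3.11), in which now $x=x_*$. Take $a=c_0r$ and $\tau=R$. Let $E_{\rm in}$ and $E_{\rm out}$ be the times in $[-R,R]$ at which $\delta(x_*(t))>\zeta r$ and $x_*(t)$ is inside or outside $\Lambda$, respectively.

On this interval $|x(t)-x_*(t)|\le Cw|s|\le C\zeta^{3/2}r$, and the packet has width $w=\zeta^2r$. By Lemma 3.1(b) and (3.6), Lemma 4.1 applies with $\eta'=O(\zeta^\infty)$ and $M=Cw$. By (3.5) and (4.3), the integral in that lemma is $\mathsf y(0)\gamma(\rho)+O(\zeta^4)$, and $\mathsf y(0)=\frac\lambda{4\pi^2}\mathcal J(\rho_*)+O(b/r)$. Since $b\ge c\zeta$, the difference
$$\langle\psi_\rho,f_\lambda(T)\psi_\rho\rangle-\frac\lambda{4\pi^2}\mathcal J(\rho_*)\gamma(\rho)\tag{4.8}$$
is $O(\zeta^2\sqrt b)$. It is also $O(\zeta^2\langle s\rangle^{-4})$, by (3.8) and Lemma 3.4. Hence it is $O(\zeta^2b^{1/4}\langle s\rangle^{-2})$.

Because $\sigma$ is invariant under the flow,
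$$\int_{x_*\in X_r}b\,d\sigma\le\frac{Cr}\Theta+\frac{2R}a\,\sigma\{\delta\le\zeta r\}\le\frac{Cr}\Theta.$$
As $\varepsilon\zeta^2/h=1/r$, Hölder's inequality shows that (4.8) contributes $O(\Theta^{-1/4})$ to (4.7). By Lemma 3.4 and $\varepsilon w=h$, the term containing $\gamma$ contributes $\frac\lambda{4\pi^2}\int\vartheta\mathcal J\,d\sigma+O(\zeta^{1/2})$. ∎

### 4.3 Distances of order one

At this scale, trajectories may return to their starting point. We control the returns by averaging over the Fermi level.

**Proposition 4.3.** *Assume (2.2). If $\lambda$ and the cutoff $\vartheta$ are independent of $h$, then $\mathcal E(\vartheta,f_\lambda)\to0$.*

*Proof.* Take $R=1$ and fix $\kappa\in(0,1)$. Let $\Pi^+$ project onto the sectors with $n_l^+(\kappa)\le n_l^-(\kappa)$, and let $\Pi^-=I-\Pi^+$. These projections commute with $K$ and $P$. For $0<\theta<\kappa$, put
$$K_\theta=K-\theta(\Pi^+-\Pi^-),\qquad T_\theta=P\,1(K_\theta\le0)\,P.$$
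The resolvent identity gives
$$\|f_\lambda(T_\theta)-f_\lambda(T)\|_1\le C_\lambda\sum_l\min(n_l^-(\kappa),n_l^+(\kappa)).\tag{4.9}$$

Fix a probability density $\varpi\in C_c^\infty(0,\kappa)$. We claim that for almost every $\rho_*$ over $\Lambda$ and every $s$,
$$h^{-1/2}\int\varpi(\theta)\langle\psi_\rho,f_\lambda(T_\theta)\psi_\rho\rangle\,d\theta\longrightarrow\frac\lambda{4\pi^2}\mathcal J(\rho_*)\gamma_*(\rho_*,s).\tag{4.10}$$
Over $\operatorname{supp}\vartheta$ the left side is $O(W(\rho))$, by (3.2) and by (3.8) at the Fermi levels $\mu_h\pm h\theta$. So (4.10) can be integrated by dominated convergence. Together with (3.3), (3.9), (4.9) and Lemma 3.4, this bounds $\limsup|\mathcal E|$ by $C_\lambda$ times the upper limit in (2.2). Letting $\kappa\to0$ then proves the proposition.

To prove (4.10), let $\mathsf r(x,\xi)=(|x|^2,x\cdot\xi)$ in the radial case, and $\mathsf r(x,\xi)=(x,\xi)$ otherwise. On $\Sigma$, the curve $\mathsf r(\Phi_t\rho_*)$ solves an autonomous equation. For almost every $\rho_*$ it is nonstationary and, by Fubini's theorem, $x_*(t)\notin\partial\Lambda$ for almost every $t$. Fix such a point and fix $s$. Then
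$$Z=\{t:\mathsf r(\Phi_t\rho_*)=\mathsf r(\rho_*)\}$$
is a discrete subgroup of $\mathbb R$, and the set $\{t:x_*(t)\notin\Lambda\}$ is $Z$-periodic.

Apply Lemma 4.1 to the direct integral of the $K_\theta$ with respect to $\varpi(\theta)d\theta$, and to the constant vector $\psi_\rho$. Take $a=c_0\delta(x_*)$ and a large fixed $\tau$. Define $E_{\rm in},E_{\rm out}$ as before, with $h^{1/4}$ in place of $\zeta r$. Then $\eta'=O(h^\infty)$ and $b\to2a/\tau$.

By (3.6), the averaged spectral measure has density at most $C\|\varpi\|_\infty\sqrt h$. So $M=O(\sqrt h)$, independently of $\tau$. Up to an error whose upper limit is $O(\tau^{-1/2})$, the left side of (4.10) therefore equals
$$h^{-1/2}\sum_\pm\int\chi\Big(\frac t{4\tau}\Big)\mathsf y(t)\,\hat\varpi(\mp t)\,\mathsf c^\pm(t)\,dt,\qquad\mathsf c^\pm(t)=\langle\psi_\rho,\Pi^\pm e^{-itK}\psi_\rho\rangle.\tag{4.11}$$

The Weyl quantization $O_j$ of each component $\mathsf r_j$ commutes with $\Pi^\pm$. On a packet centered at $\rho'$, the operator $(O_j-\mathsf r_j(\rho'))^N$ has size $O(h^{N/2})$. Splitting the spectrum of $O_j$ midway between $\mathsf r_j(\rho)$ and $\mathsf r_j(\Phi_t\rho)$ gives
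$$|\mathsf c^\pm(t)|\le C_{N,\tau}\langle\operatorname{dist}(t,Z)/\sqrt h\rangle^{-N},\qquad|t|\le4\tau.$$
The function $Y$ is analytic within distance $a$ of $Z$. So (4.11) equals
$$h^{-1/2}\sum_{z\in Z}\sum_\pm\chi\Big(\frac z{4\tau}\Big)\mathsf y(z)\,\hat\varpi(\mp z)\,\gamma_z^\pm+o(1),\qquad\gamma_z^\pm=\int\chi\Big(\frac{t-z}{t_1}\Big)\mathsf c^\pm(t)\,dt,$$
where $t_1\le t_0$ is smaller than the gaps of $Z$. By (3.6), uniformly in $z$ and $\tau$,
$$|\gamma_z^\pm|\le\int t_1|\hat\chi(t_1\omega)|\,d\nu_\rho(\omega)\le C\sqrt h.$$
Also $\gamma_0^++\gamma_0^-=\gamma(\rho)+O(h^\infty)$.

Let $h\to0$ and then $\tau\to\infty$. The term $z=0$ tends to the right side of (4.10). For $z\ne0$, periodicity makes the two parts of the integral in (4.2) cancel in the limit. Thus $Y(z)\to1$ and $\mathsf y(z)\to0$. Since $\mathsf y$ is bounded and $\hat\varpi$ decreases rapidly, the sum over $z\ne0$ tends to zero. ∎

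## 5 Asymptotic analysis near the boundary

We localize near the boundary with $\vartheta_\beta=e^{-2\beta\delta/h}$, where $0<\beta\le1$.

### 5.1 Local parametrix

Let $S_k$ be the operator on $L^2(0,\infty)$ with kernel $\frac{\sin k(y-y')}{\pi(y-y')}$, and set
$$\mathcal T_\lambda(k,\beta)=2\pi^2\operatorname{Tr}\big(e^{-\beta y}f_\lambda(S_k)e^{-\beta y}\big).$$

**Lemma 5.1.** *There is a constant $\mathcal C_1(\lambda)$, depending only on $\lambda$, such that*
$$\mathcal T_\lambda(k,\beta)-\lambda\ln(k/\beta)\to\mathcal C_1(\lambda),\qquad\beta\to0.$$
*The left side is bounded by $C_\lambda(1+|\ln k|)$.*

*Proof.* Let $v_s(y)=\sqrt{2\beta}\,e^{isy-\beta y}$. Then $\int|v_s\rangle\langle v_s|\,ds=4\pi\beta e^{-2\beta y}$, and
$$\omega(s):=\langle v_s,S_kv_s\rangle=\frac1\pi\int_{-k}^k\frac{\beta\,ds'}{(s-s')^2+\beta^2}.$$
Put $\iota=1_{[-k,k]}$. The operator $I+(e^\lambda-1)S_k$ is the Wiener–Hopf operator with symbol $e^{\lambda\iota}=|o|^2$, where $o$ is outer. Its inverse is $BB^*$, where $B$ has symbol $1/o$. The reproducing kernel $v_s$ is an eigenvector of $B^*$, with eigenvalue of modulus $e^{-\lambda\omega(s)/2}$. This classical factorization gives
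$$\mathcal T_\lambda=\frac\pi{2\beta}\int g_\lambda(\omega(s))\,ds,\qquad g_\lambda(\omega)=\frac{1-e^{-\lambda\omega}}{1-e^{-\lambda}}-\omega.$$

Write $g_\lambda(\omega)=g_\lambda'(\iota)(\omega-\iota)+O((\omega-\iota)^2)$. Since $g_\lambda'(0)-g_\lambda'(1)=\lambda$, the linear term contributes
$$\lambda\int_0^\infty\frac{\min(u,2k)}{u^2+\beta^2}\,du=\lambda\Big(\ln\frac{2k}\beta+1\Big)+o(1),$$
with an error bounded by $C_\lambda(1+|\ln k|)$.

The remainder is $O(\langle(|s|-k)/\beta\rangle^{-2})$, so its contribution is bounded. At $s=\pm(k-\beta u)$ we have $\omega\to\frac12+\frac1\pi\arctan u$. By dominated convergence, this contribution has a limit independent of $k$. ∎

### 5.2 Reduction to a half-space

At almost every $x_0\in\partial\Lambda$, the sets $(\Lambda-x_0)/h$ converge to a half-space $\{y\cdot\mathbf n>0\}$, and $\delta(x_0+hy)/h\to|y\cdot\mathbf n|$. Suppose that functions $\phi_h$ are supported in a fixed ball and satisfy $|\phi_h|\le Ce^{-c\delta/h}$. If $\phi_h(x_0+hy)\to\phi(x_0,y\cdot\mathbf n)$ for all such $x_0$ and all $y$ with $y\cdot\mathbf n\ne0$, then
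$$\frac1h\int\phi_h\,dx\to\int_{\partial\Lambda}\int_{\mathbb R}\phi(x_0,u)\,du\,dS(x_0).\tag{5.1}$$
This follows from dominated convergence in local graph coordinates.

**Lemma 5.2.** *For fixed $\beta$ and $\lambda$, as $h\to0$,*
$$2\pi^2(2\pi h)^{d-1}\operatorname{Tr}\vartheta_\beta f_\lambda(T)\to\int_{\mathcal B}\mathcal T_\lambda(k,\beta),\tag{5.2}$$
$$\Xi_h(\beta):=\frac12\int_{x\in\Lambda}(1-\vartheta_\beta)\mathcal J\,d\sigma-L(h)\to\int_{\mathcal B}\Big(\ln\frac\beta k+\gamma_E\Big).\tag{5.3}$$

*Proof.* In the variable $y=(x-x_0)/h$, the kernel of $hK-e_h$ is $O(\langle y-y'\rangle^{-\infty})$. It converges pointwise to the kernel of $p(x_0,D)-2$. Thus $hK\to p(x_0,D)$ strongly. Zero is not an eigenvalue of the limit, so $Q$ converges strongly to $1(|D|^2\le\mu-V(x_0))$. The projections $P$ also converge strongly.

Let $\Omega$ be a unit ball in the variable $y$. The operator $(hK-e_h)1_\Omega$ converges in Hilbert–Schmidt norm. Since $Q=Q\,\phi(hK-e_h)(hK-e_h)$ for a fixed continuous $\phi$, so does $Q1_\Omega$.

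Writing $f_\lambda(t)=t\,\tilde f(t)$, we have $f_\lambda(T)=PQ\tilde f(QPQ)QP$. Hence $\operatorname{Tr}1_\Omega\vartheta_\beta f_\lambda(T)$ converges to the same trace for the half-space operator. It is bounded by a constant times the value of $\vartheta_\beta$ at the center of $\Omega$. Integrate over the center and apply (5.1). A Fourier transform along the boundary decomposes the half-space operator into the operators $S_k$, with measure $(2\pi)^{1-d}d\xi'$. This gives (5.2).

Next, time reversal gives $\mathsf m(-t)=\mathsf m(t)$. Therefore
$$\int_{x\in\Lambda}(1-\vartheta_\beta)\mathcal J\,d\sigma-2\int_h^\infty\frac{\mathsf m(t)}{t^2}dt=\int_{x\in\Lambda}\int_{x(t)\notin\Lambda}\big(1_{|t|\le h}-\vartheta_\beta(x)\big)\frac{dt}{t^2}\,d\sigma.$$
The inner integral is $O(h^{-1}\vartheta_\beta(x))$, so (5.1) applies. In the limit, trajectories are straight lines with normal velocity $\pm2k$, and $d\sigma=dx\,d\xi'/(2k)$ for each sign. The limit is
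$$2\int_{\mathcal B}\int_0^\infty\Big[\Big(\frac1u-\frac1{2k}\Big)_+-\frac{e^{-2\beta u}}u\Big]du=2\int_{\mathcal B}\big(\ln(4\beta k)+\gamma_E-1\big).$$
With (2.1), this proves (5.3). ∎

The same rescaling, with $t$ in place of $h$, gives $\mathsf m(t)=At+o(t)$ as $t\downarrow0$. If $\partial\Lambda$ is $C^2$, Taylor expansion of the signed distance along trajectories improves the error to $O(t^2)$. This proves the assertions after (2.1).

## 6 Proofs of main results

### 6.1 Partial proof of Theorem 2.2

We first extend Proposition 4.2 to general test functions.

**Lemma 6.1.** *In the setting of Proposition 4.2,*
$$|\mathcal E(\vartheta,f)|\le C_\alpha\|f\|_\alpha(1+\ln\Theta)^{-3/2}.$$

*Proof.* Let $\|f\|_\alpha=1$. Let $\mathsf k$ be the even entire function with Fourier transform $e^{-\omega^4}$. Shifting the contour by $\pm i$ gives $|\mathsf k(z)|\le C\exp(-|\operatorname{Re}z|+C|\operatorname{Im}z|^{4/3})$. For $n\ge1$, put $\varphi_n=\varphi*n\mathsf k(n\,\cdot)$, and define $f^{[n]}$ by $f^{[n]}\circ\mathsf t=\varphi_n$. Then
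$$|\varphi(u)-\varphi_n(u)|\le Cn^{-2}e^{-\alpha|u|},\qquad|\varphi_n(z)|\le Ce^{Cn^{4/3}-\alpha|\operatorname{Re}z|}\quad(|\operatorname{Im}z|\le\pi).$$

Set $\mathsf w_n(\lambda)=\frac1{2\pi i}[\varphi_n(-\lambda+i\pi)-\varphi_n(-\lambda-i\pi)]$, so that $\int\mathsf w_n=0$. Integrating $\varphi_n(z)/(1-e^{z-u})$ around the strip gives $\varphi_n(u)=\int\mathsf w_n(\lambda)\mathsf t(u+\lambda)\,d\lambda$. Thus
$$f^{[n]}=\int\mathsf w_n(\lambda)f_\lambda\,d\lambda,\qquad|\mathsf w_n(\lambda)|\le Ce^{Cn^{4/3}-\alpha|\lambda|}.\tag{6.1}$$

By (4.1) with exponent $\alpha/4$, we have $|\mathcal E(\vartheta,f_\lambda)|\le Ce^{\alpha|\lambda|/4}$. A weighted geometric mean with Proposition 4.2 gives $|\mathcal E(\vartheta,f_\lambda)|\le Ce^{\alpha|\lambda|/2}\Theta^{-c}$ for some $c=c(\alpha)>0$. Hence
$$|\mathcal E(\vartheta,f)|\le Cn^{-2}+Ce^{Cn^{4/3}}\Theta^{-c}.$$
Choose $n=\max(1,c'(\ln\Theta)^{3/4})$ with $c'$ small. ∎

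By the definitions,
$$\Delta_h(f)=2\pi^2\mathcal E(1-\vartheta_\beta,f)+2\pi^2(2\pi h)^{d-1}\operatorname{Tr}\vartheta_\beta f(T)+I_0(f)\,\Xi_h(\beta).\tag{6.2}$$
Take a dyadic partition of unity $\sum_{j\ge1}\vartheta^{(j)}=1$ on $\Lambda$ in the variable $\delta$, with $\vartheta^{(j)}$ supported in $X_{r_j}$ and $r_j=2^{-j}$. For $r_j\ge h$, the function $(1-\vartheta_\beta)\vartheta^{(j)}$ is $C\min(1,\beta r_j/h)$ times a cutoff at scale $r_j$.

The remaining pieces lie in $\{\delta\le4h\}$, where we use $1-\vartheta_\beta\le2\beta\delta/h$. By (3.9) and $\mathcal J\le C/\delta$, together they contribute $O(\beta\|f\|_\alpha)$. Therefore
$$|\mathcal E(1-\vartheta_\beta,f)|\le C\|f\|_\alpha\Big(\beta+\sum_{r_j\ge h}\frac{\min(1,\beta r_j/h)}{(1+\min(j,\log_2(r_j/h)))^{3/2}}\Big).\tag{6.3}$$
The sum is bounded uniformly in $h$. For $\beta=1$, the second term of (6.2) is $O(\|f\|_\alpha)$ by (3.9), summed over the shells. The third is $O(\|f\|_\alpha)$ by (5.3). This proves the first assertion of Theorem 2.2.

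### 6.2 Proof of Theorem 2.1

Assume (2.2) and take $f=f_\lambda$. By Proposition 4.3, the contribution of each fixed $j$ to $\mathcal E(1-\vartheta_\beta,f_\lambda)$ tends to zero. Bounding the other pieces as in (6.3), we obtain
$$\limsup_{h\to0}|\mathcal E(1-\vartheta_\beta,f_\lambda)|\le C_\lambda\sum_{i\ge0}\frac{\min(1,\beta2^i)}{(1+i)^{3/2}}.$$
The right side tends to zero with $\beta$. Let $h\to0$ and then $\beta\to0$ in (6.2). By Lemmas 5.1 and 5.2, the terms $\ln(k/\beta)$ cancel, and
$$\Delta_h(f_\lambda)\to A\,\mathcal C(\lambda),\qquad\mathcal C(\lambda)=\mathcal C_1(\lambda)+\gamma_E\lambda.\tag{6.4}$$
By Section 6.1, the functions $\lambda\mapsto\Delta_h(f_\lambda)$ are locally Lipschitz, uniformly in $h$. Integrating (3.1) therefore gives (2.3), with $\frac1{2\pi^2}\int_0^\lambda\mathcal C$ in place of $\mathcal G(\lambda)$.

The function $\mathcal C$ does not depend on $d$, $V$ or $\Lambda$. As in [XHXZZ], one known case now determines it. Take the GUE with $\Lambda=(0,2)$. Condition (2.2) holds, since the eigenvalues are $h(2j+1)$. The expected number of particles beyond $2$ tends to zero, so (1.3) applies.

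Here $A=1$, $k=1$ and $\mathsf m(t)=\operatorname{dist}(t,\pi\mathbb Z)$. Hence
$$L(h)=\int_h^{\pi/2}\frac{t\,dt}{\sin^2t}+\ln4-1+o(1)=\ln(8n)+o(1).$$
Comparison with (1.3) gives $\mathcal C=2\pi^2\mathcal G'$. ∎

### 6.3 Proof of Theorem 2.2: completion

Insert Gauss's integral for $\Psi$ into the definition of $I_1$, and use
$$\int f_\lambda(\mathsf t(u))\cos(\omega u)\,du=\frac{\pi\sin\lambda\omega}{\sinh\pi\omega}.$$
An integration by parts then gives
$$I_1(f_\lambda)=\int_0^\infty\Big(\frac{\pi\sin\frac{\lambda v}{2\pi}}{2\sinh^2\frac v2}-\frac{\lambda e^{-v}}v\Big)dv=\lambda\Big(1-\operatorname{Re}\Psi\Big(1+\frac{i\lambda}{2\pi}\Big)\Big)=2\pi^2\mathcal G'(\lambda).\tag{6.5}$$
The last step uses $\frac d{dz}\ln G(1+z)=\frac12\ln2\pi-\frac12-z+z\Psi(1+z)$.

Thus $\Delta_h(f_\lambda)\to AI_1(f_\lambda)$ by (6.4). Since $|\Delta_h(f_\lambda)|\le Ce^{\alpha|\lambda|/2}$, dominated convergence in (6.1) extends this to each $f^{[n]}$. Finally, $\|f^{[n]}-f\|_{\alpha/2}\to0$, and the functionals $\Delta_h$ and $I_1$ are uniformly bounded in this norm. ∎

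### 6.4 Proof of Theorem 2.5

Take $R=1$. By (3.3),
$$\operatorname{Tr}1(|K|\le\kappa)=(2\pi h)^{-d}\int\nu_\rho([-\kappa,\kappa])\,d\rho.\tag{6.6}$$
For $\kappa\le2$, Lemma 3.2 bounds the integrand by $C\sqrt h\,W(\rho)$.

*Case 1.* This is the usual argument for aperiodic flows [DG]. If $\rho_*$ is not periodic and $s$ is fixed, then (3.4), (3.5) and Lemma 3.1(b) give
$$\nu_\rho([-\kappa,\kappa])\le C\kappa\int_{|t|\le1/\kappa}|\mathsf c_\rho|\,dt\le C\kappa\sqrt h+O(h^\infty).$$
By Fatou's lemma, the upper limit in (2.2) is at most $C\int\min(\kappa,\langle s\rangle^{-4})\,ds$, which tends to zero with $\kappa$.

*Case 2.* For a single well with simple turning points, the Bohr–Sommerfeld rule [HR] shows that the eigenvalues near $\mu$ are at least $ch$ apart. So one of $n^\pm(\kappa)$ vanishes when $\kappa<c/2$.

*Case 3.* By Sard's theorem, the nonnegative critical values of $r^2(\mu-V(r))$ form a compact null set, which contains $0$. Let $\mathcal O$ be a closed neighborhood of this set, and let $\mathbf M=-h^2\Delta_{S^{d-1}}$.

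Consider a sector whose $\mathbf M$-eigenvalue lies outside $\mathcal O$. At energy $\mu$, its radial operator has either no allowed region, or a single well with simple turning points. As in Case 2, such sectors do not contribute to (2.2) for $\kappa<c(\mathcal O)$.

The other sectors are counted by (6.6), with the integrand replaced by its minimum with $\|1_{\mathcal O}(\mathbf M)\psi_\rho\|^2$. The latter is $O(h^\infty)$ if $|x_*\wedge\xi_*|^2\notin\mathcal O$. So these sectors contribute at most $C\sigma\{|x\wedge\xi|^2\in\mathcal O\}$. This tends to zero as $\mathcal O$ shrinks, because $|x\wedge\xi|^2$ has an absolutely continuous distribution under $\sigma$.

*Arbitrary potentials.* Let $E_j$ be the eigenvalues of $H$. By (6.6), the measures $h^{d-1}\sum_j\delta_{(E_j-\mu)/h}$ have bounded mass on $[-2,2]$. Every sequence $h\to0$ has a subsequence along which they converge weakly there. Along it, (2.2) holds for $\mu_h=\mu+h\theta$ whenever $\theta\in[-1,1]$ is not an atom of the limit. Thus the errors tend to zero for almost every $\theta$. They are uniformly bounded by Section 6.1, so they tend to zero in $L^1$. ∎

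### 6.5 Proof of Proposition 2.6

We use the standard description of a symmetric double well [HR, HS]. The eigenvalues near $\mu$ form exponentially close pairs $E<E'$, and consecutive pairs are at distance comparable to $h$. The eigenfunctions of a pair are $(v(x)\pm v(-x))/\sqrt2+o(1)$ in $L^2$, where $v$ is a normalized eigenfunction of the well containing $\Lambda$. The semiclassical measure of $v$ is the invariant probability measure on the orbit, so $\|Pv\|^2\to\varrho$.

Choose a pair within $O(h)$ of $\mu$, and put $\mu_h=E$. Let the superscripts $0$ and $1$ refer to a Fermi level just below $E$ and to the level $E'$, respectively. Both levels satisfy (2.2). In trace norm,
$$T=T^0+\tfrac12|Pv\rangle\langle Pv|+o(1),\qquad T^1=T^0+|Pv\rangle\langle Pv|+o(1).$$
Theorem 2.1 gives $F_h^1/F_h^0\to e^{\lambda\varrho}$. A determinant is affine along a rank-one perturbation, so
$$F_h/F_h^0\to\tfrac12(1+e^{\lambda\varrho})=e^{\lambda\varrho/2}\cosh(\lambda\varrho/2).$$
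Since $\operatorname{Tr}T-\operatorname{Tr}T^0\to\varrho/2$, this proves the first claim. The ratios $F_h/F_h^0$ are analytic and uniformly bounded near $\lambda=0$. By Vitali's theorem their derivatives converge, which gives the correction to $\mathsf C_4$. ∎
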